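\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\sS}{\sigma_S}
\newcommand{\sT}{\sigma_T}
\newcommand{\sP}{\sigma_P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Quasineutral limit at the marginal Bohm criterion]{Quasineutral limit of the Euler-Poisson system for ions\\ at the marginal Bohm criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

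\begin{abstract}
We justify the quasineutral limit of the time-dependent Euler-Poisson system for ions when a subsonic plasma reaches an absorbing wall exactly at the ion sound speed. The limit flow has a square root singularity at the wall. It is joined to the Debye sheath, of width $\e$, by a layer of width $\e^{4/5}$ described by the tritronqu\'ee solution of the first Painlev\'e equation. The result holds for every positive potential drop in planar, cylindrical and spherical symmetry. In a general three-dimensional domain it holds under a spectral condition on the sheath, which we verify for small drops.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way a quasineutral plasma connects to the sheath that covers an absorbing wall. Let $\Omega$ be a smooth bounded domain of $\R^3$, or of $\R^j\times\mathbb T^{3-j}$ so as to include slabs and cylinders. The ions have density $n$, velocity $u$ and temperature $T>0$, and the electrons have the Boltzmann density $e^{-\phi}$. We consider
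\begin{equation}\label{EP}
\left\{\begin{aligned}
&\pa_tn+\dv(nu)=Ze^{-\phi},\\
&\pa_tu+u\cdot\na u+T\na\ln n=\na\phi-\big(Z'+Ze^{-\phi}/n\big)u,\\
&\e^2\Delta\phi+e^{-\phi}=n,\qquad \phi|_{\pa\Omega}=\phi_b .
\end{aligned}\right.
\end{equation}
Here $\e$ is the scaled Debye length and $\phi_b$ is smooth. The constants $Z,Z'\ge0$ are rates of ionization and friction, and both may vanish. Let $\nu$ be the outer normal. Our solutions will satisfy $u\cdot\nu>\sqrt T$ on $\pa\Omega$, so $(n,u)$ needs no boundary condition. Setting $\e=0$ gives
\begin{equation}\label{E}
\pa_tn+\dv(nu)=Zn,\qquad \pa_tu+u\cdot\na u+c^2\na\ln n=-(Z+Z')u,\qquad \phi=-\ln n,
\end{equation}
where $c=\sqrt{1+T}$ is the ion sound speed.

Without boundaries, this limit is due to Cordier and Grenier \cite{CG}. G\'erard-Varet, Han-Kwan and Rousset treated walls on which a subsonic normal velocity is prescribed \cite{GHR1}. They then treated absorbing walls under the \emph{strict} Bohm criterion $u\cdot\nu>c$, for small sheaths and small tangential velocity \cite{GHR2}. Jung, Kwon and Suzuki studied supersonic flows in annular domains \cite{JKS}.

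A plasma which is subsonic in the bulk is expected to satisfy the Bohm criterion with \emph{equality}, see Riemann's review \cite{Rie}. The condition $u\cdot\nu=c$ is the one usually imposed on \eqref{E} in applications. The electric field of the limit flow is then infinite at the wall, whereas the field of the sheath vanishes at infinity, so the two cannot be matched directly. This is the \emph{plasma-sheath matching problem} \cite{RSTK}.

For steady one-dimensional flows, Franklin and Ockendon \cite{FO} solved it formally by inserting a Painlev\'e I layer. In the same setting, Slemrod and Sternberg \cite{SS} proved the quasineutral limit until the ions reach the sound speed, and Slemrod \cite{Sl1,Sl2} analyzed the equation of the transition layer. Nishibata, Ohnawa and Suzuki \cite{NOS} proved the long time stability of small sonic sheaths over a constant state. To our knowledge, the limit from \eqref{EP} to a singular sonic flow has not been justified for the evolution problem, even in one dimension. We do so here.

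\subsection{Main result}
Near the wall we use as coordinates the nearest point $y\in\pa\Omega$ and the \emph{distance} $x$ to $\pa\Omega$. We set $\nu=-\na x$ and write $u=v\nu+w$ with $w\perp\nu$. The statement involves three objects.

\smallskip\noindent\emph{The plasma.} A smooth solution $(n^0,u^0,\phi^0)$ of \eqref{E} on $I\times\Omega$, with $I$ an open interval, is called \emph{choked} if $(\ln n^0,u^0)$ is a smooth function of $(t,y,\sqrt x)$ up to the wall and
\begin{equation}\label{choked}
v^0=c-\alpha(t,y)\sqrt x+O(x),\qquad \alpha>0 .
\end{equation}
We denote by $n_0,w_0$ the traces of $n^0,w^0$. The \emph{potential drop} is $\Phi_b=\phi_b+\ln n_0$. It is positive when the wall repels electrons.

\smallskip\noindent\emph{The sheath.} Let
$$h(v)=\tfrac12(v^2-c^2)-c^2\ln(v/c),\qquad \Psi(v)=h(v)+\ln v .$$
For $\Phi_b>0$, the sonic sheath $V(t,y,z)$, $z\ge0$, is the decreasing solution of
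\begin{equation}\label{sheath}
\pa_z^2\Psi(V)=\frac{cn_0}{V}\big(1-e^{-h(V)}\big),\qquad \Psi(V)|_{z=0}=\Psi(c)+\Phi_b,\qquad V|_{z=\infty}=c .
\end{equation}
We call it \emph{spectrally stable} if the system linearized about it has no mode $e^{\lambda t+ik\cdot y}\hat X(z)$ with $\operatorname{Re}\lambda\ge0$ and $k\in\R^2$. The condition at $z=\infty$ is specified in \eqref{mode}. This property depends only on $T$ and $\Phi_b$.

\smallskip\noindent\emph{The transition layer.} Let $\mathsf y$ be the real tritronqu\'ee solution of $\mathsf y''=\mathsf y^2-s$, which behaves like $-\sqrt s$ at $+\infty$. Let $s_0$ be its largest real pole. The function $\cP(X)=\mathsf y(s_0+X)$ decreases from $+\infty$ to $-\infty$ on $(0,\infty)$, and we call $X_*$ its zero. The width of the layer is
$$L(t,y)=\e^{4/5}\,(c\,n_0\,\alpha)^{-2/5}.$$

\begin{theorem}\label{main}
Let $(n^0,u^0,\phi^0)$ be a choked flow on $I\supset[0,t_*]$ with $\Phi_b>0$. Assume one of the following.
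\begin{itemize}
\item[(a)] The domain, the flow and $\phi_b$ have planar, cylindrical or spherical symmetry, with $w^0=0$. The size of $\Phi_b$ is arbitrary.
\item[(b)] $\Phi_b\le\Phi_*$, where $\Phi_*>0$ depends only on $T$.
\item[(c)] The sheath is spectrally stable for every value taken by $\Phi_b$.
\end{itemize}
Then for small $\e$ there is a classical solution $(n^\e,u^\e,\phi^\e)$ of \eqref{EP} on $[0,t_*]\times\overline\Omega$ with the following properties, uniformly in $(t,y)$.

\noindent{\bf i)} The difference $\mathsf D^\e=(n^\e-n^0,u^\e-u^0,\phi^\e-\phi^0)$ satisfies
$$|\mathsf D^\e|\le \frac{C\e^2}{(x+\e)^2}+\frac{C\e^{3/5}}{(x+\e^{4/5})^{1/4}},\qquad C^{-1}\sqrt\e\le\|\mathsf D^\e(t)\|_{L^2(\Omega)}\le C\sqrt\e .$$

\noindent{\bf ii)} Locally uniformly in $z\ge0$ and in $X>0$,
$$v^\e(t,y,\e z)\to V(t,y,z),\qquad \frac{v^\e(t,y,LX)-c}{\alpha\sqrt L}\to\cP(X).$$

\noindent{\bf iii)} In a fixed neighbourhood of the wall, $v^\e$ is strictly decreasing in $x$. It equals $c$ on exactly one surface, $x=(X_*+o(1))L(t,y)$.
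\end{theorem}

No smallness is required of the flow, of its tangential velocity, of the curvature of the wall or of $t_*$. As in \cite{GHR1,GHR2}, the limit flow is given and the initial data are prepared. The conclusions persist under perturbations of the data of size $\e^K$, see Theorem \ref{nonlin}.

We follow the scheme of \cite{GHR2}: we construct accurate approximate solutions and then prove that they are stable. Both steps change at the sonic point.
\begin{enumerate}
\item The sheath decays only like $z^{-2}$, and three scales interact. Instead of computing an expansion, we gain a power of $\e$ by correcting the residual at each scale in turn, within fixed classes of symbols. This way of organizing matched asymptotics comes from singular analysis, see \cite{Gri}.
\item Outside the transition layer the flow is subsonic, so the weights of Goodman \cite{Goo} used in \cite{GHR2} no longer damp all waves. The acceleration $-\pa_xv$ damps precisely the wave that they miss. We combine the two effects in one energy identity.
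\item The remaining error is confined to $x\lesssim\e$, where we use the spectral condition. Conditions of this kind are classical for viscous layers \cite{GR,MZ}. For $k=0$ we verify it at every amplitude, by two identities in Lagrangian variables.
\end{enumerate}

\subsection{About choked flows}
The classical steady discharge between two plates is choked. For $Z=1$ and $Z'=0$ it is given by $u^0=(0,0,U(x_3))$ and
$$n^0=(c^2+U^2)^{-1},\qquad 2c\arctan(U/c)-U=x_3,\qquad |x_3|<c(\pi/2-1).$$
For $Z=Z'=0$, an example is the decaying plasma $n^0=e^{-t-U^2/2c^2}$, $U-U^3/3c^2=x_3$, in $|x_3|<2c/3$. Theorem \ref{main} applies to both, on any bounded time interval and for any $\Phi_b>0$.

In general, with $\rho_0=\ln n_0$, the equations force
\begin{equation}\label{alpha}
\alpha^2=c(2Z+Z')-(w_0\cdot\na\nu)\cdot w_0-c\big(\pa_t\rho_0+w_0\cdot\na\rho_0+\dv_{\pa\Omega}w_0+c\dv\nu\big).
\end{equation}
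For analytic traces, the positivity of this expression is the only constraint.

\begin{proposition}\label{exist}
Let $\pa\Omega$, $\rho_0$ and $w_0$ be real analytic, and let the right-hand side of \eqref{alpha} be positive at $t=0$. Then a choked flow with these traces exists for $t$ near $0$. Its smooth initial values can be chosen freely away from the wall.
\end{proposition}

\subsection{Overview and classification}
The regimes of outflow are as follows.
\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
$v^0$ at the wall & Condition for \eqref{E} & Layers & Result\\ \hline
$0\le v^0<\sqrt T$ & $v^0$ prescribed & $\e$ & \cite{GHR1}\\ \hline
$\sqrt T<v^0<c$ & $\Phi_b=0$ & none & \cite{GHR2}\\ \hline
$v^0=c$ & $v^0=c$ & $\e$ and $\e^{4/5}$ & Theorem \ref{main}\\ \hline
$v^0>c$ & none & $\e$ & \cite{GHR2}, small sheaths\\ \hline
\end{tabular}
\end{center}
We do not settle spectral stability for large $\Phi_b$ and $k\ne0$. Nor do we treat limit flows that are sonic on only a part of the wall.

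Section \ref{secBL} constructs the approximate solutions. Sections \ref{secL} and \ref{secN} prove their linear and nonlinear stability.

\section{Derivation of the boundary layers}\label{secBL}

We write $\rho=\ln n$ and $U=(\rho,u,\phi)$. We fix $x_0$ so small that on $\{0<x\le 2x_0\}$ the coordinates $(y,x)$ are smooth, $v^0>\sqrt T$ and $c-v^0\approx\sqrt x$. Beyond this collar we extend $x$ as a smooth positive function. Let $\chi$ be a cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and let $\chi_0=\chi(x/x_0)$.

Let $r_1\ge1$ be smooth, with $r_1(s)=s$ for $s\ge2$. We set $\theta=1/9$ and
\begin{gather*}
\delta=\e^{1/5},\quad \eta=\e^{4/5},\quad d=x+\e,\quad r=\eta\, r_1(x/\eta),\quad a=r^{5/2}d^{-2},\quad b=1+\e\eta d^{-2},\\
\sS=d/r,\qquad \sT=\sqrt a,\qquad \sP=(\eta/r)^{1/4}.
\end{gather*}
The weight $a\approx(\e/d)^2+\sqrt r$ is the expected size of $v-c$. The bounded functions $\sS,\sT,\sP$ are small in the sheath, in the transition layer and in the plasma respectively. We have
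\begin{equation}\label{weights}
\sS\sT\sP=\delta,\quad \sS\sT=r^{1/4},\quad r=\sS^4a^2,\quad (\e/d)^2=\sP^{10}a,\quad a\lesssim r^{1/4}b,\quad db\lesssim r .
\end{equation}
We write $f\in S(m)$ if $f$ and all its derivatives with respect to $\pa_t,\pa_y,d\pa_x$ are $O(m)$, uniformly in $\e$. Away from the wall, all derivatives are meant. Finally we put
$$U_S=\big(\ln(cn_0/V),\,V\nu+w_0,\,\Psi(V)-\ln(cn_0)\big)\big|_{z=x/\e},\qquad v_T=c+\alpha\sqrt L\,\cP(d/L).$$

\begin{theorem}\label{approx}
Let $U^0$ be a choked flow with $\Phi_b>0$, and let $K>0$. There are an open interval $J\supset[0,t_*]$, constants $x_1,c_1>0$ and, for small $\e$, smooth functions $U_a$ on $\overline J\times\overline\Omega$ such that:

\noindent{\bf i)} $U_a$ satisfies the Poisson equation and the boundary condition exactly. It satisfies the evolution equations up to $O(\e^K)$ in $L^\infty(J;H^3)$.

\noindent{\bf ii)} $U_a\in S(1)$, $\pa_xU_a\in S(a/d)$ and $|U_a-U^0|\lesssim\sP^3a$.

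\noindent{\bf iii)} For $x\le x_1$, we have $U_a-U_S\in S(\sS^\theta)$ and $v_a-v_T\in S(\sT^\theta a)$.

\noindent{\bf iv)} For $x\le x_1$, we have $v_a\ge\sqrt T+c_1$, $|v_a-c|\lesssim a$ and $-\pa_xv_a\ge c_1a/d$.

\noindent In case {\rm(a)} of Theorem \ref{main}, $U_a$ has the same symmetry as $U^0$.
\end{theorem}

\subsection{The equations near the wall}
In the collar we use the unknown $Y=(v,f)$, where
$$f=(g,\ell,w),\qquad g=h(v)-\rho-\phi,\qquad \ell=\ln(nv).$$
Thus $\phi=\Psi(v)-g-\ell$, and $g+c^2\ell$ equals the Bernoulli function $v^2/2+T\rho-\phi$ up to a constant. Let $D_y=\pa_t+w\cdot\na$ and $Z_1=Ze^{-\rho-\phi}$, and let $\Pi$ be the tangential projection. The evolution equations read
\begin{align*}
v\pa_x\ell&=D_y\rho+\dv w+v\dv\nu-Z_1,\\
\pa_x(g+c^2\ell)&=D_yv-(w\cdot\na\nu)\cdot w+(Z'+Z_1)v,\\
v\pa_xw&=\Pi\big(D_yw+v\,w\cdot\na\nu+\na(T\rho-\phi)\big)+(Z'+Z_1)w .
\end{align*}
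Hence \eqref{EP} says that $R(Y)=(R_f,R_P,R_b)$ vanishes, where
\begin{equation}\label{res}
\begin{gathered}
R_f=\pa_xf-G(Y),\qquad R_P=\e^2\Delta\big(\Psi(v)-g-\ell\big)-F(v,g,\ell),\\
R_b=\big(\Psi(v)-g-\ell\big)|_{x=0}-\phi_b,\qquad F=\frac{e^\ell}{v}\big(1-e^{g-h(v)}\big).
\end{gathered}
\end{equation}
Here $G(Y)$ is smooth in $(t,y,x,Y)$, affine in $\pa_{t,y}Y$, and contains no normal derivative.

System \eqref{E} becomes $\pa_xf=G(Y)$, $g=h(v)$. In particular $\pa_xf^0$ is smooth in $(t,y,\sqrt x)$. Since $h(v)\sim(v-c)^2$, we have $\pa_xg^0|_{x=0}=\alpha^2$, and this is \eqref{alpha}.

\begin{proof}[Proof of Proposition \ref{exist}]
Take $\sigma=c-v$ as the independent variable and $(x,\ell,w)(t,y,\sigma)$ as the unknown. Let $G_j$ be the coefficient of $\pa_jY$ in $G$, for $j\in\{t,y_1,y_2\}$. The system becomes
$$\pa_\sigma f=(\pa_\sigma x)\,G(Y)-\sum_j(\pa_jx)\,G_j\,\pa_\sigma Y,\qquad g=h(c-\sigma).$$
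It is linear in $\pa_\sigma(x,\ell,w)$. At $\sigma=0$ we impose $(x,\ell,w)=(0,\rho_0+\ln c,w_0)$. There $\pa_jx=0$, so the matrix of this linear system is triangular, and it is invertible because \eqref{alpha} is positive.

The Cauchy-Kovalevskaya theorem gives an analytic solution, with $x=\sigma^2/\alpha^2+O(\sigma^3)$. Thus $\sigma$ is an analytic function of $(t,y,\sqrt x)$, and we have a choked flow in a collar. Extend its initial values smoothly to the interior and solve the Cauchy problem there. By finite speed of propagation, the two solutions can be glued for small $|t|$.
\end{proof}

\subsection{The profiles and the first approximation}
The first integral of \eqref{sheath} shows that $V=V_*(\sqrt{cn_0}\,z+z_0)$. Here $V_*$ is a fixed function with $V_*'<0$, and $z_0$ is a smooth function of $\Phi_b$ that tends to $+\infty$ as $\Phi_b\to0$. It also shows that the derivative of $(V_*-c)^{-1/2}$ is an analytic function of $V_*-c$, equal to $6^{-1/2}$ at $0$. Hence $V_*=c+6z^{-2}+O(z^{-3})$, and this expansion can be differentiated. Therefore
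\begin{equation}\label{tail}
V(t,y,x/\e)-c-\frac{6\e^2}{cn_0d^2}\in S\big((\e/d)^3\big).
\end{equation}

We use the following classical facts about Painlev\'e I, see \cite{JK}. The function $\mathsf y$ is meromorphic and real on $\R$. It satisfies $\mathsf y=-\sqrt s\,(1+O(s^{-5/2}))$ in a sector around the positive axis. At a pole, $\mathsf y(s_0+X)=6X^{-2}+O(X^2)$.

Let us check that $p=\mathsf y'$ is negative up to the last pole. The function $\mathsf yp^2-p-p'^2/2$ has derivative $p^3$ and tends to $0$ at $+\infty$. At a last zero of $p$ it would be both positive and equal to $-p'^2/2$, which is impossible. A real pole exists because $\mathsf y''\ge\mathsf y^2+1$ for $s\le-1$. It follows that $-\pa_xv_T\approx a/d$. With $g_T=\alpha^2(d+Ls_0)$, the choice of $L$ gives
\begin{equation}\label{PI}
c^{-1}\e^2\pa_x^2v_T=n_0\big((v_T-c)^2-g_T\big).
\end{equation}

Let $\mu\lesssim1$ be a product of powers of $\delta,\sS,\sT,\sP$. We define classes of corrections and of residuals by
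\begin{align*}
\dot Y\in\cY(\mu)&\iff \dot v\in S(\mu a),\quad \dot g\in S(\mu r),\quad (\dot\ell,\dot w)\in S(\mu),\quad \pa_x\dot f\in S(\mu b),\\
R\in\cR(\mu)&\iff R_f\in S(\mu b),\quad R_P\in S(\mu a^2),\quad R_b\in S(\mu|_{x=0}).
\end{align*}
For $x\ge x_0$ both classes reduce to $S(\mu)$, and there we use the unknown $U$. We pass from $Y$ to $U$ with a cutoff, which only creates errors quadratic in the corrections.

Two observations govern the calculus in these classes.

First, $F=(v-c)^2F_1+gF_2$ with $F_1,F_2$ smooth, and $F_1=-F_2=e^\ell/c$ at $(v,g)=(c,0)$. Thus $a^{-2}F$ is a smooth function of $a$ and of
$$[Y]=\big((v-c)/a,\ g/a^2,\ \ell\big).$$

Second, by \eqref{weights}, $\e^2\pa_x^2$ maps $S(\mu a)$ into $S(\mu\sP^{10}a^2)$. For $\dot Y\in\cY(\mu)$, the terms $\e^2(\Delta-\pa_x^2)\dot v$ and $\e^2\Delta\dot f$ lie in the smaller class $S(\mu\sP^{10}\sqrt r\,a^2)$.

In particular, if $(v-c,f)\in\cY(1)$ with $v$ bounded below, and $\dot Y\in\cY(\mu)$ with $\mu$ small, then
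\begin{equation}\label{taylor}
R'(Y)\dot Y\in\cR(\mu),\qquad R(Y+\dot Y)-R(Y)-R'(Y)\dot Y\in\cR(\mu^2).
\end{equation}

We write $Y^0(r)$ for $Y^0(t,y,r)$ and define the first approximation $Y^\flat$ by
\begin{align*}
v^\flat&=v^0(r)+\chi_0\Big(v_T-c+\alpha\sqrt r+V-c-\frac{6\e^2}{cn_0d^2}\Big),\\
f^\flat&=f^0(r)+(x-r)\,\pa_xf^0|_{x=0}+\chi_0\,\alpha^2(\e+Ls_0)\,(1,0,0).
\end{align*}
Let $\ell_0=\ln(cn_0)$, $Y_S=(V,0,\ell_0,w_0)$ and $Y_T=(v_T,g_T,\ell_0,w_0)$. From \eqref{choked}, \eqref{tail} and the expansions of $\cP$ at $0$ and $\infty$, we get $(v^\flat-c,f^\flat)\in\cY(1)$ and
\begin{equation}\label{faces}
[Y^\flat]-[Y_S]\in S(\sS),\qquad [Y^\flat]-[Y_T]\in S(\sT),\qquad Y^\flat-Y^0\in\cY(\sP^4)\ \text{ on }x\ge2\eta .
\end{equation}

Both $\pa_xf^\flat$ and $G(Y^\flat)$ equal $\pa_xf^0|_{x=0}$ modulo $S(a)$, and $S(a)\subset S(\sS\sT b)$. Comparison with \eqref{sheath}, \eqref{PI} and \eqref{E} through \eqref{faces} then shows that $R(Y^\flat)$ belongs to $\cR(\sS)$, to $\cR(\sT)$ and to $\cR(\sP^4)$. Since $\min(\sS,\sT,\sP^4)\le\sS^\theta\sT^\theta\sP^{4(1-2\theta)}$, we obtain
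\begin{equation}\label{start}
R(Y^\flat)\in\cR(\delta^\theta\sP^3).
\end{equation}

\subsection{Well-posedness of the linearized problems}

\begin{lemma}[Transition layer]\label{lemT}
Let $0\le\beta\le1$. Suppose that $H$ is $O(X^{\theta-4})$ on $(0,1]$ and $O(X^\beta)$ on $[1,\infty)$, together with all its $X\pa_X$ derivatives. There are a function $\psi$ and a constant $\tilde g$, depending linearly and continuously on $H$, such that
$$\psi''-2\cP\psi+\tilde g=H,$$
and $\psi$ is $O(X^{\theta-2})$ on $(0,1]$ and $O(X^{\beta-1/2})$ on $[1,\infty)$, in the same sense.
\end{lemma}

\begin{proof}
At infinity $-2\cP\sim2\sqrt X$. By the Liouville-Green approximation, the nonzero homogeneous solutions oscillate with amplitude of order $X^{-1/8}$.

Set $\psi_0=-H/2\cP$ and $\psi_{j+1}=\psi_j''/2\cP$ for large $X$. Then $\psi_0+\dots+\psi_{m-1}$ solves the equation with $\tilde g=0$ up to $O(X^{\beta-5m/2})$. For $m\ge3$, variation of constants from infinity removes this error with a correction $O(X^{\beta+3/4-5m/2})$, each derivative of which loses at most $X^{1/4}$. The resulting solution does not depend on $m$, because no nonzero homogeneous solution is $o(X^{-1/8})$. It therefore satisfies all the bounds at infinity.

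Continue it to $(0,\infty)$. Since $2\cP=12X^{-2}+O(X^2)$, there are homogeneous solutions $\psi_-=X^{-3}+O(X)$ and $\psi_+\sim X^4$. The function $-\frac17\big(\psi_-\int_0^X\psi_+H+\psi_+\int_X^1\psi_-H\big)$ is a particular solution of size $O(X^{\theta-2})$. So our solution equals $CX^{-3}+O(X^{\theta-2})$ for some constant $C$.

Now $\cP'=-12X^{-3}+O(X)$ at $0$, $\cP'=O(X^{-1/2})$ at infinity, and $\cP'''-2\cP\cP'+1=0$. It remains to add $C\cP'/12$ and to take $\tilde g=C/12$.
\end{proof}

\begin{lemma}[Plasma]\label{lemP}
Consider \eqref{E} in the unknowns $(\rho,u)$, linearized about $U^0$, on $\{x>\eta\}$. Let the source $H\in S(1)$ vanish for $t\le t_0$. There is a solution $W=(\dot\rho,\dot u)$ which, uniformly in $\eta$, satisfies
$$W\in S(1),\qquad \dot v\in S(\sqrt x),\qquad \dot g\in S(x),\qquad \pa_x\dot f\in S(1).$$
Here $\dot f=(h'(v^0)\dot v,\ \dot\rho+\dot v/v^0,\ \dot w)$.
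\end{lemma}

\begin{proof}
On $x=\eta$ there is exactly one incoming characteristic, and we impose $\dot v=0$. This condition is maximally dissipative and the boundary is not characteristic. Hence there is a unique smooth solution vanishing for $t\le t_0$, see \cite{BS}.

\emph{Energy estimate.} The energy $n^0(c^2\dot\rho^2+|\dot u|^2)/2$ has normal flux $n^0c\,|\dot u+c\dot\rho\nu|^2/2+O(\sqrt x)|W|^2$. The only unbounded term in its balance is
$$n^0(\dot u\cdot\na u^0)\cdot\dot u=\frac{n^0\alpha}{2\sqrt x}\,\dot v^2+O(|W|^2).$$
The quantities $\dot v$ and $\dot u+c\dot\rho\nu$ together control $W$. With a weight equal to $e^{\sqrt x}$ near the wall, we thus obtain on bounded time intervals
\begin{equation}\label{outer}
\|W(t)\|_{L^2}^2+\int_{t_0}^t\|x^{-1/4}W\|^2_{L^2}\le C\int_{t_0}^t\int|H|\,|W| .
\end{equation}

\emph{Tangential derivatives.} In a boundary chart, use an orthonormal frame $(\nu,e_1,e_2)$ that is constant along the normals. The system reads
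$$\pa_tW-A\pa_xW+\sum A_j\pa_{y_j}W+x^{-1/2}BW=H .$$
Its matrices are smooth in $(t,y,\sqrt x)$, and $A-v^0\mathrm{Id}$ is constant, with eigenvalues $0,\pm c$. Hence $A^{-1}\in S(x^{-1/2})$ and $\pa_{t,y}A\in S(\sqrt x)$.

Apply $\pa_{t,y}^\gamma$, which preserves the boundary condition, and express $\pa_xW$ in the commutators by means of the equation. The new source is bounded by
$$C\sum_{|\gamma'|\le|\gamma|}\big(|\pa^{\gamma'}_{t,y}W|+|\pa_{t,y}^{\gamma'}H|\big)+Cx^{-1/2}\sum_{|\gamma'|<|\gamma|}|\pa_{t,y}^{\gamma'}W| .$$
Cutoffs in $y$ add terms of the first kind. Away from the wall we apply all derivatives, and on the overlap the equation gives the normal ones. By \eqref{outer}, Gronwall's lemma and induction on $|\gamma|$, all these derivatives are bounded in $L^\infty_tL^2$.

\emph{Pointwise bounds.} We have $\pa_x\dot f=G'(Y^0)\dot Y$ modulo $S(1)$. So $\pa_x\dot f$ is bounded in $L^2_xH^m_{t,y}$ for every $m$. Since $\dot g=0$ at $x=\eta$, we get $\dot f=O(1)$ and $\dot g=O(\sqrt x)$, hence $\dot v=O(1)$, with all tangential derivatives. The same equation now gives $\pa_x\dot f=O(1)$, hence $\dot g=O(x)$ and $\dot v=O(\sqrt x)$. Applying $x\pa_x$ to it repeatedly gives the remaining bounds.
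\end{proof}

\subsection{The cascade of corrections}
We say that $Y$ has \emph{order} $(j,k)$ if
$$Y-Y^\flat\in\cY(\delta^\theta),\qquad R(Y)\in\cR(\mu),\qquad \mu=\delta^j\sP^k .$$
We only consider $j\ge\theta$ and $k\in\theta\mathbb N\cap[0,3]$. Since $\delta\lesssim\sS,\sT,\sP$, such a $Y$ satisfies \eqref{faces} with the weights $\sS^\theta,\sT^\theta,\sP^\theta$. All the corrections below lie in $\cY(\mu)$. By \eqref{taylor} their quadratic errors lie in $\cR(\mu\delta^\theta)$, and we may ignore them.

\medskip\noindent
{\bf a) From order $(j,k)$ with $k>0$ to order $(j+\theta,k-\theta)$.} We must gain the factor $\sS^\theta\sT^\theta$. We make three corrections, each with $\dot f\in S(\mu r)$. For each of them,
$$G'(Y)\dot Y\in S(\mu a)\subset S(\mu\sS\sT b).$$
Each is multiplied by $\chi_0$. This is harmless, because $\sS\sT\approx1$ where $\chi_0\neq1$.

\emph{Fluxes.} Take $\dot v=0$ and $\dot f=-\int_0^xR_f$. Since $k<4$, we have $\int_0^x\mu b\lesssim\mu r$. After this correction $R_f\in S(\mu\sS\sT b)$, while $R_P$ and $R_b$ stay in their classes.

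\emph{Sheath.} Take $\dot f=0$ and $\dot v=\psi/\Psi'(V)$. Modulo $\cR(\mu\sS^\theta)$, the linearized Poisson and boundary operators are $\pa_z^2\psi-(\pa_z^2p/p)\psi$ and $\psi(0)$, where $p=\pa_z\Psi(V)\approx-(1+z)^{-3}$. The function $H=-\chi(x/\eta)R_P$ belongs to $S(\delta^j(1+z)^{-4})$. We set
$$\psi=-p(z)\Big(\frac{R_b}{p(0)}+\int_0^zp(s)^{-2}\int_s^\infty pH\;ds\Big)\in S\big(\delta^j(1+z)^{-2}\big)\subset S(\mu a).$$
This solves the linearized equation with source $H$, and $\psi(0)=-R_b$. Moreover $\sS\approx1$ where $\chi(x/\eta)\ne1$. After this correction, $R(Y)\in\cR(\mu\sS^\theta)$.

\emph{Transition layer.} As a function of $X=d/L$,
$$H=-\chi_0\,\big(1-\chi(x/\e)\big)\,R_P/(n_0\alpha^2L)$$
satisfies the assumptions of Lemma \ref{lemT} with $\beta=1-k/4$ and with bounds $O(\delta^j)$. So do its derivatives in $(t,y)$. We take
$$\dot v=\alpha\sqrt L\,\psi\in S(\mu\sS^\theta a),\qquad \dot g=\alpha^2L\,\tilde g\in S(\mu r)=S(\mu\sS^4a^2),\qquad \dot\ell=\dot w=0 .$$
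Modulo $S(\mu\sS^\theta\sT^\theta a^2)$, the linearized Poisson operator applied to this correction is
$$c^{-1}\e^2\pa_x^2\dot v-n_0\big(2(v_T-c)\dot v-\dot g\big)=n_0\alpha^2LH .$$
Also $\sT\approx1$ where $x\le\e$, $\pa_x\dot g=0$, and $R_b$ changes by $O(\delta^{j+\theta})$. After this correction, $R(Y)\in\cR(\mu\sS^\theta\sT^\theta)$, as required.

\medskip\noindent
{\bf b) From order $(j,0)$ to order $(j,\theta)$.} Since $\sP\approx1$ for $x\le2\eta$, only the region $x\ge2\eta$ matters. There, modulo $\cR(\delta^j\sP^\theta)$, we may replace $R'(Y)$ by the linearization about $Y^0$ of \eqref{res} with $\e=0$.

For $x\ge\eta$ we have $R_f\in S(\delta^j)$ and $R_P\in S(\delta^jx)$. We first cancel $R_P$ by changing the potential only, with $\dot\phi=-\dot g=R_P/n^0$. This changes $R_f$ by an element of $S(\delta^j)$.

We then cut off the remaining residual near the left end of the time interval, and cancel it by Lemma \ref{lemP}, with $\dot\phi=-\dot\rho$. Evaluating the sum of the two corrections at $(t,y,r)$ extends it to an element of $\cY(\delta^j)$ on $\Omega$, without changing it for $x\ge2\eta$. We reach order $(j,\theta)$ on a slightly shorter time interval.

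\begin{proof}[Proof of Theorem \ref{approx}]
By \eqref{start}, $Y^\flat$ has order $(\theta,3)$. Repeating a) leads to order $(3+\theta,0)$. From then on, each use of b) followed by a) increases $j$ by $\theta$. After finitely many steps the residual is smaller than any prescribed power of $\e$.

We then add a negligible term to $\phi$ so that the boundary condition holds, and define $\rho_a$ by the Poisson equation. This gives i).

Every component of every correction lies in $S(\sP^3a)$. For the corrections in b), this is because $\delta^3\lesssim\sP^3a$. Together with \eqref{faces}, this gives ii), iii) and the first two bounds in iv).

We have $-\pa_xv_T\approx a/d$ and $\pa_x(v_a-v_T)\in S(\sT^\theta a/d)$. So the last bound holds for $C\e\le x\le x_1$, if $C$ is large and $x_1$ is small. For $x\le C\e$ it follows from iii) and $\pa_zV<0$. All the steps preserve the symmetries of case (a).
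\end{proof}

\section{Linear stability}\label{secL}

Let $N=e^{\rho_a}$, $M=e^{-\phi_a}$ and $D=\pa_t+u_a\cdot\na$. In this section $X=(\rho,u,\phi)$ is a perturbation, and $W=(\rho,u)$. The linearized system is
\begin{equation}\label{lin}
\left\{\begin{aligned}
&D\rho+N^{-1}\dv(Nu)=B_\rho X+H_\rho,\\
&Du+u\cdot\na u_a+T\na\rho-\na\phi=B_uX+H_u,\\
&\e^2\Delta\phi=N\rho+M\phi,\qquad \phi|_{\pa\Omega}=0 .
\end{aligned}\right.
\end{equation}
The matrix $B$ comes from $Z$ and $Z'$, and satisfies $|B|+\e|\na B|\lesssim1$. Near the wall we set
$$m=u+c\rho\nu,\qquad q=\rho+\phi,\qquad \Gamma^2=|m|^2+q^2+\e^2|\na X|^2 .$$
Thus $\Gamma$ controls everything except the long sound wave that travels against the flow.

For the sheath itself, take \eqref{lin} on $\{z>0\}$ with $\e=1$, $B=H=0$, $u_a=V\nu$, $N=1/V$ and $M=Ne^{-h(V)}$. We have normalized $cn_0=1$ and $w_0=0$ by a dilation and a Galilean transformation. A \emph{mode} is a nonzero solution $e^{\lambda t+ik\cdot y}\hat X(z)$, with $\operatorname{Re}\lambda\ge0$ and $k\in\R^2$, such that
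\begin{equation}\label{mode}
\int_0^\infty(1+z)^{\beta-1}\big(\Gamma^2+(1+z)^{-2}|X|^2\big)\,dz<\infty\qquad\text{for some }\beta>0 .
\end{equation}

\begin{proposition}\label{spec}
{\bf i)} There is $\Phi_*(T)>0$ such that no mode exists when $\Phi_b\le\Phi_*$.

{\bf ii)} No mode with $k=0$ exists, whatever the value of $\Phi_b>0$.
\end{proposition}

\begin{proposition}\label{propL}
Make the assumptions of Theorem \ref{main}, and in case {\rm(a)} let $H$ be symmetric. For small $\e$ and $t\le t_*$, the solution of \eqref{lin} with $W|_{t=0}=0$ satisfies
$$\|W\|_{L^2(0,t;L^2)}\le C\e^{-1}\|H\|_{L^2(0,t;H^1)} .$$
\end{proposition}

Parts A, B and C below deduce Proposition \ref{propL} from Proposition \ref{spec}. Parts D and E prove Proposition \ref{spec}.

\bigskip\noindent{\bf A. The energy identity}

For $\varsigma\in(0,1]$, define
\begin{align*}
e&=\tfrac12N\big(c^2\rho^2+|u|^2\big)+\tfrac12\e^2\big(T|\na\rho|^2+(1-\varsigma)(\dv u)^2+\varsigma|\na u|^2\big),\\
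\mathbf F&=e\,u_a+N(T\rho-\phi)u+\e^2\Big((1-\varsigma)T\dv u\,\na\rho+\varsigma\,(T\na\rho-\na\phi)\cdot\na u+\varsigma\dv u\,\na\phi\Big).
\end{align*}
Multiply the first two equations of \eqref{lin} by $c^2N\rho$ and $Nu$. Apart from the flux, the coupling terms leave $-q\dv(Nu)$ on the right.

Next apply $\e\na$ and $\e\dv$, and form the balance of the second part of $e$. We use
$$\na u:\na^2\phi=\dv u\,\Delta\phi+\dv(\na\phi\cdot\na u-\dv u\,\na\phi).$$
The coupling terms now leave $\e^2\Delta\phi\dv u=\big(Nq+(M-N)\phi\big)\dv u$. The two terms $Nq\dv u$ cancel.

By Theorem \ref{approx} we have $|\na U_a|+d|\na^2U_a|\lesssim a/d$, $|M-N|\lesssim\e^2a/d^2$ and $\pa_tN+\dv(Nu_a)=O(1)$. Hence
$$\pa_te+\dv\mathbf F+N(u\cdot\na u_a)\cdot u=O(a/d)\big(\Gamma|X|+\Gamma^2\big)+\mathcal G,$$
where $|\mathcal G|\lesssim|X|^2+\e^2|\na X|^2+|H|^2+|\na H|^2$.

For $x\le x_1$, Theorem \ref{approx} iv) gives
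$$(u\cdot\na u_a)\cdot u\ge \frac ad\big(c_1(u\cdot\nu)^2-C\Gamma|X|\big)-C|X|^2 .$$
Since $|X|\lesssim|u\cdot\nu|+\Gamma$, we obtain there
\begin{equation}\label{local}
\pa_te+\dv\mathbf F+\frac ad\big(c_2|X|^2-C\Gamma^2\big)\le\mathcal G,\qquad c_2>0.
\end{equation}
For $x\ge x_1$, the last term on the left can be included in $\mathcal G$.

Let $\omega(x)$ be a weight that is constant away from the wall. Since $\phi=0$ on $\pa\Omega$,
\begin{equation}\label{flux}
\int_\Omega\omega\dv\mathbf F=\int_{\pa\Omega}\omega\,\nu\cdot\mathbf F+\int_\Omega\omega'\cF-\frac{c\e^2}2\int_\Omega(\Delta\omega')\,\phi^2,\qquad \cF=\nu\cdot\mathbf F+c\e^2\big(\phi\Delta\phi+|\na\phi|^2\big).
\end{equation}
Using the Poisson equation and $c^2=T+1$, we find
\begin{equation}\label{split}
\cF=\cQ+(v_a-c)e+c(M-N)\phi^2,
\end{equation}
where, in a frame with $\nu=e_1$,
\begin{align*}
\cQ&=\tfrac N2\Big(c\,\big|m-\tfrac qc\nu\big|^2+\big(c+\tfrac Tc\big)q^2\Big)+\e^2\big((1-\varsigma)\cQ_0+\varsigma\cQ_1\big),\\
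\cQ_0&=c|\na\phi|^2+\tfrac c2\big(T|\na\rho|^2+(\dv u)^2\big)+T\dv u\,\pa_1\rho,\\
\cQ_1&=c|\na\phi|^2+\tfrac c2\big(T|\na\rho|^2+|\na u|^2\big)+T\na\rho\cdot\na u_1+\sum_{j=2,3}\big(\pa_1\phi\,\pa_ju_j-\pa_j\phi\,\pa_ju_1\big).
\end{align*}
The form $\cQ_0$ is positive definite in $(\na\phi,\na\rho,\dv u)$, because $c^2>T$. Minimizing $\cQ_1$ over $\na\rho$ and $\na\phi$ leaves at least
$$\tfrac1{4c}|\na u_1|^2+\big(\tfrac c2-\tfrac1{2c}\big)\big(|\na u_2|^2+|\na u_3|^2\big),$$
so $\cQ_1$ is positive definite as well. On the wall $v_a>c$ and $\phi=0$. Therefore, with $c_0>0$ and $C$ independent of $\varsigma$,
\begin{equation}\label{pos}
c_0\big(q^2+\e^2|\na\phi|^2+\varsigma\Gamma^2\big)\le\cQ\le C\Gamma^2,\qquad \nu\cdot\mathbf F|_{\pa\Omega}\ge-C\varsigma\,\e^2|\na\phi|^2 .
\end{equation}

\bigskip\noindent{\bf B. The weighted estimate}

Take $\varsigma=1$, and $\omega=d^\beta e^{-A\e/d}$ for $x\le x_1$. Then $\omega'=(\beta+A\e/d)\,\omega/d$. Put $z_1=A/\beta$.

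For $z_1\e\le x\le x_1$ we have $\omega'\le2\beta\omega/d$ and $\e^2|\Delta\omega'|\le C\beta\omega a/d$. By \eqref{local}--\eqref{pos}, the interior integrand is there at least
$$\frac\omega d\Big(\big(c_0(\beta+A\e/d)-Ca\big)\Gamma^2+(c_2-C\beta)\,a|X|^2\Big),$$
with $C$ independent of $A$ and $\beta$. For $x\le z_1\e$ we have $v_a>c$ when $\e$ is small. So the same lower bound holds there, up to an error $C(A,\beta)\e^{\beta-1}\phi^2$.

We first fix $\beta>0$ small. Since $a\lesssim(\e/d)^2+\sqrt r$, we can then take $A$ large and decrease $x_1$ so that the coefficient of $\Gamma^2$ is at least $c_0\beta/2$. Set
$$\cE=\int_\Omega\omega e,\qquad \cD=\int_{x<x_1}d^{\beta-1}\big(\Gamma^2+a|X|^2\big).$$
Testing the Poisson equation with $d^\beta\phi$ gives $\int d^\beta(\phi^2+\e^2|\na\phi|^2)\lesssim\cE$, since $\beta$ is small. This takes care of $\mathcal G$.

Elliptic regularity at scale $\e$, the trace theorem and interpolation give, for every $\iota>0$,
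$$\e\,\|\e\na\phi\|^2_{L^2(\pa\Omega)}\le\iota\|\rho\|^2_{L^2(x<\e)}+C_\iota\|\phi\|^2_{L^2(x<\e)} .$$
This takes care of the boundary term. We conclude that, for some $c_3>0$,
\begin{equation}\label{estB}
\frac{d\cE}{dt}+c_3\cD\le C\cE+C\|H\|_{H^1}^2+C\e^{\beta-1}\|\phi\|^2_{L^2(x<z_1\e)} .
\end{equation}

\bigskip\noindent{\bf C. The estimate in the sheath and the end of the proof of Proposition \ref{propL}}

Let $\mathcal L(\lambda,k)\hat X$ denote the residuals of the three equations linearized about a frozen sheath, evaluated on $e^{\lambda t+ik\cdot y}\hat X(z)$. The parameters $(n_0,w_0,\Phi_b)$ range over the compact set of their values. Let $\cD_R$ be the integral in \eqref{mode} restricted to $(0,R)$, with the exponent $\beta$ of part B. In case (a) we only consider $k=0$. By assumption (c) or by Proposition \ref{spec}, there are no modes.

\begin{lemma}\label{frozen}
For every $\iota>0$ there is $R$ such that
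$$\|\hat\phi\|^2_{L^2(0,z_1)}\le\iota\,\cD_R(\hat X)+R\,\|\mathcal L(\lambda,k)\hat X\|^2_{L^2(0,R)}$$
for all parameters, all $k$, all $\lambda$ with $\operatorname{Re}\lambda\ge0$, and all $\hat X\in H^1(0,R)$ with $\hat\phi(0)=0$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $R_j\to\infty$ and $\|\hat\phi_j\|_{L^2(0,z_1)}=1$. Since $\cD_{R_j}\le1/\iota$, the sequence $k_j$ is bounded and $\hat X_j$ is bounded in $H^1_{loc}$. Along a subsequence, the parameters and $k_j$ converge, and $\hat X_j$ converges weakly to some $\hat X$. This limit satisfies \eqref{mode}, $\hat\phi(0)=0$ and $\hat\phi\ne0$.

If $\lambda_j$ has a bounded subsequence, $\hat X$ is a mode, which is excluded. If $|\lambda_j|\to\infty$, the first two equations give $\hat\rho=\hat u=0$. Then $\hat\phi''=(M+|k|^2)\hat\phi$, so $\hat\phi$ grows exponentially, contrary to \eqref{mode}.
\end{proof}

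Fix $t_2>t_*$ in $J$. By causality, we may replace $H$ by $0$ after the time $t$ of the statement. We extend $X$ by $0$ to negative times. Let $\vartheta=(t_2-t)^p$ and $\gamma=p/(t_2-t)$, so that $\vartheta'=-\gamma\vartheta$.

We have $\e^\beta\|\phi\|^2_{L^2}\lesssim\cE$. So there is a constant $\Lambda$ such that the last term of \eqref{estB} is at most $\gamma\cE/2$ when $\e\gamma\ge\Lambda$. For large $p$, it follows that
\begin{equation}\label{estC}
\int_0^{t_2}\vartheta^2(\cE+c_3\cD)\le C\int_0^{t_2}\vartheta^2\|H\|_{H^1}^2+C\e^{\beta-1}\int_{\e\gamma\le\Lambda}\vartheta^2\|\phi\|^2_{L^2(x<z_1\e)},
\end{equation}
with $C$ independent of $p$.

Take a partition $\sum\chi_i^2=1$ in $(t,y)$, subordinate to cells of size $l\e$ with bounded overlap. In case (a), the $\chi_i$ depend on $t$ only. Consider a cell that meets $\{\e\gamma\le\Lambda\}$, with centre $(t_i,y_i)$. Take normal coordinates at $y_i$ and rescale all variables by $\e$.

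On $0<z<R$, the function $\chi_i\vartheta X$ solves the system frozen at $(t_i,y_i)$, with $\pa_t$ replaced by $\pa_t+\e\gamma(t_i)$. For $p\gg l\Lambda$, the error is at most
$$C_R\Big(\frac1l+\frac{l\Lambda^2}p+o(1)\Big)\,\vartheta\,\big|(X,\e\na X,\e^2\na^2\phi)\big|+C\vartheta|H| .$$
The three small factors come from the derivatives of $\chi_i$, from the variation of $\e\gamma$, and from freezing the coefficients by Theorem \ref{approx} iii). The last one tends to $0$ with $\e$.

Take the Fourier transform in $(t,y)$, apply Lemma \ref{frozen} and sum over the cells. Elliptic regularity bounds $\e^2\na^2\phi$ on $\{x<R\e\}$ by $(\rho,\phi)$ on $\{x<(R+1)\e\}$, in $L^2$. Hence the last term of \eqref{estC} is at most
$$\Big(C\iota+C_R\big(l^{-1}+l\Lambda^2p^{-1}+o(1)\big)^2\Big)\int_0^{t_2}\vartheta^2\cD+C_R\int_0^{t_2}\vartheta^2\|H\|^2_{L^2}.$$
We choose $\iota$, then $l$, then $p$, and finally $\e$, so that the first term is absorbed. Since $\cE\gtrsim\e^\beta\|W\|^2_{L^2}$ and $\vartheta\approx1$ on $[0,t_*]$, Proposition \ref{propL} follows. \qed

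\bigskip\noindent{\bf D. Small sheaths: proof of Proposition \ref{spec} i)}

After a translation, the sheath is $V_*(z)$ on $z>z_0$, and $z_0\to\infty$ as $\Phi_b\to0$. Part A applies with $\e=1$, $d=z$, $a=z^{-2}$ and $\mathcal G=0$, and its constants do not depend on $z_0$.

Apply it to the real and imaginary parts of a mode, and add. We take $\varsigma=z_0^{-3/2}$ and $\omega=z^\beta\chi(z/R)$. The time derivative contributes $2\operatorname{Re}\lambda\int\omega e\ge0$. We need an exponent $\beta$ that is independent of the mode, so we first show that \eqref{mode} holds with a fixed small $\beta=\beta_0(T)$.

Choose $\beta_0$ as in part B, and let \eqref{mode} hold with some $\beta<\beta_0$. Use part A with $\varsigma=1$ and the weights
$$z^{\beta_0}(1+z/R')^{\beta-\beta_0}\chi(z/R).$$
By \eqref{split} and \eqref{pos}, $|\cF|\lesssim\Gamma^2+z^{-2}|X|^2$. So by \eqref{mode}, the terms containing a derivative of $\chi$ vanish as $R\to\infty$. The remaining weight has logarithmic derivative between $\beta/z$ and $\beta_0/z$. As in part B, the integrand is therefore coercive for $z\ge C(\beta)$, uniformly in $R'$. Letting $R'\to\infty$ gives \eqref{mode} with $\beta_0$.

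We now return to $\varsigma=z_0^{-3/2}$, take $\beta=\beta_0$, and let $R\to\infty$ in the same way. For large $z_0$ we have $z^{-2}\ll\varsigma$, so the terms $Cz^{-2}\Gamma^2$ are absorbed. We are left with
$$\int_{z_0}^\infty z^{\beta_0-1}\big(|q|^2+|\na\phi|^2+z^{-2}|X|^2\big)\,dz\le C\varsigma\,z_0^{\beta_0}\,|\pa_z\phi(z_0)|^2 .$$
We have $\phi(z_0)=0$ and $\Delta\phi=Nq+O(z^{-4})\phi$. Multiplying this equation by $\chi(z-z_0)\pa_z\bar\phi$ gives, uniformly in $k$,
$$|\pa_z\phi(z_0)|^2\le C\int_{z_0}^{z_0+1}\big(|q|^2+|\na\phi|^2\big)\,dz .$$
Since $\varsigma z_0\to0$, we get $X=0$ when $z_0$ is large. \qed

\bigskip\noindent{\bf E. Sheaths of any amplitude: proof of Proposition \ref{spec} ii)}

The letters introduced in this part are local to it. Let $k=0$. The modulus of the tangential velocity is nondecreasing in $z$, so it vanishes by \eqref{mode}. We write $u$ for the normal component $u\cdot\nu$.

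\smallskip
{\bf 1) Behaviour at infinity.} Suppose that $\lambda=0$. Then $\rho+u/V$ and $Vu+T\rho-\phi$ are constant. They are $O(\Gamma+z^{-2}|X|)$, so they vanish. Hence $\phi$ solves the linearization of \eqref{sheath} with $\phi(0)=0$. It is thus a multiple of $p\int_0^zp^{-2}$, where $p=\pa_z\Psi(V)$. This function grows like $z^4$, so $X=0$.

Suppose that $\lambda\ne0$. The equations and \eqref{mode} give $\liminf_{z\to\infty}(|X|+|\pa_z\phi|)=0$. The first order system for $(X,\pa_z\phi)$ converges to a constant one at the integrable rate $z^{-2}$. The imaginary exponents $i\xi$ of the limit system are given by
$$-i\lambda=\xi\Big(c\pm\sqrt{T+(1+c\xi^2)^{-1}}\Big).$$
Both functions on the right have a positive derivative for $\xi\ne0$, so these exponents are simple. By the Levinson theory \cite[Chapter IV]{Cop}, every solution either decays exponentially or stays away from zero. Hence $X$ decays exponentially. All the weights below grow at most polynomially, so infinity contributes no boundary terms.

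\smallskip
{\bf 2) The profile.} We use the transit time $\tau\le0$, defined by $d\tau=-dz/V$ and $\tau=0$ at the wall. Primes denote $d/d\tau$. We write $D=\lambda+d/d\tau$ and $\ip{f_1}{f_2}=\operatorname{Re}(f_1\bar f_2)$. Set
$$g=V',\quad s=1-T/V^2,\quad E=sg,\quad \kappa=MV=e^{-h(V)},\quad \alpha=E'/E,\quad \gamma=g'/g .$$
Thus $E$ is the electric field, and
$$E'=1-\kappa,\quad M'=-MVE,\quad \kappa'=-Mg(V^2-c^2),\quad E^2=2\int_c^V(1-\kappa)s\,dV .$$
The functions $V,s,E,E'$ increase, while $M$ and $\kappa$ decrease. We claim that
\begin{equation}\label{prof}
0\le\gamma\le\alpha,\qquad \alpha^2\le V,\qquad (g/V)^2\le\tfrac12(1-\kappa)sV .
\end{equation}

For the first bound, $\alpha-\gamma=s'/s\ge0$. Since $ds/dV$ decreases, we have $E^2\,ds/dV\le(1-\kappa)s^2$, which says that $s'/s\le\alpha$.

For the second, $|d\kappa/dV|\le Vs$, so $(1-\kappa)^2\le VE^2$.

For the third, combine $E^2\le2(1-\kappa)s(V-c)$ with $s^2V^4=(1+V^2-c^2)^2\ge4V(V-c)$.

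\smallskip
{\bf 3) Lagrangian variables.} With $m=\rho+u/V$ and $b=Vu+T\rho$, the fluid equations are
\begin{equation}\label{mb}
m'=-\lambda\rho,\qquad b'=\phi'-\lambda Vu .
\end{equation}
Introduce the ion displacement $\zeta=-V\int_{-\infty}^\tau\rho$ and the electron charge $Q=\int_{-\infty}^\tau\kappa\phi$. The system becomes
\begin{equation}\label{lag}
\phi'=VQ-\zeta,\qquad v:=D\zeta=u+g\zeta/V,\qquad Dv=Q-M\zeta+\big((1-s)\zeta'\big)' .
\end{equation}
Define
\begin{gather*}
H=Q+M\phi/E,\qquad q=\phi'-\alpha\phi,\qquad w=\lambda\zeta,\qquad \pi=EH+(1-s)\zeta'-v,\\
\chi=\int_{-\infty}^\tau v,\qquad e=\chi-\zeta,\qquad f=sq-e .
\end{gather*}
From \eqref{lag} we get $(EH)'=Q-M\zeta$ and $(Eq)'=g(EH-s\zeta')$. It follows that
\begin{equation}\label{rel}
\begin{gathered}
H'=Mq/E,\qquad \pi=\lambda\chi,\qquad De=\pi,\qquad (Eq)'=g(\pi+w),\qquad f'=\pi-\gamma(f+e),\\
EH=sv+\pi+(1-s)w,\qquad V\pi=Eq+\phi-b .
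\end{gathered}
\end{equation}

\smallskip
{\bf 4) A monotone quantity.} Let $\mu=M/(sE)$ and
$$S=2\ip H\pi-\frac{|\pi|^2+(1-s)|w|^2}E-\mu\big(|f|^2+|e|^2\big).$$
We have $\pi'=\lambda v=w'+\lambda w$ and $\operatorname{Re}\lambda\ge0$. So \eqref{rel} gives
$$2E\ip H{\pi'}\ge(|\pi|^2)'+(1-s)(|w|^2)',\qquad 2\ip{H'}\pi\ge\mu\big(|f|^2+|e|^2\big)'+2\mu\gamma\ip f{f+e}.$$
The functions $1/E$ and $(1-s)/E$ decrease, and $-\mu'\ge\mu(VE+\gamma)$. Also
\begin{equation}\label{sq}
|f|^2+|e|^2+2\ip f{f+e}=2|f|^2+|f+e|^2\ge0 .
\end{equation}
Therefore
\begin{equation}\label{mono}
S'\ge\mu VE\big(|f|^2+|e|^2\big)\ge\tfrac12\kappa s|q|^2,\qquad S(-\infty)=0 .
\end{equation}

\smallskip
{\bf 5) Use of the boundary condition.} Let $\varpi=E\int_\tau^0E^{-2}$ and $\omega=\varpi M/s$. The function $\varpi$ is positive for $\tau<0$, vanishes at $0$, and satisfies $\varpi''=(E''/E)\varpi\ge0$. So it is convex and decreasing.

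By \eqref{rel}, $\phi''-(E''/E)\phi=(\pi+w)/s$. Pair this equation with $2\varpi\zeta/V=2\varpi(Q-\phi'/V)$ and integrate by parts over $\tau<0$. We use $\phi(0)=0$ and $\kappa-E''/(EV)=M/(sV)$. This gives
\begin{equation}\label{second}
0=\int\frac{2\varpi}{sV}\ip{\pi+w}\zeta+\frac{\varpi g}{V^2}|\phi'|^2+\frac{2\omega}V\ip\phi{\phi'}+|\varpi'|\Big(\frac{|\phi'|^2}V+2\kappa|\phi|^2\Big).
\end{equation}
Here $\ip w\zeta\ge0$ and $\ip\pi\chi\ge0$. We insert the identity
$$\zeta=(1-\kappa)(VH-\phi')+\kappa(\chi-\phi'+q-e),$$
which follows from $VH-\phi'=\zeta+\kappa\phi/E$ and $\chi-\phi'+q-e=\zeta-\alpha\phi$. There are three contributions to estimate.

First, the definition of $S$ and Young's inequality give
$$\frac{2\varpi(1-\kappa)}{sV}\ip\pi{VH-\phi'}+\frac{\varpi g}{V^2}|\phi'|^2\ge\frac{\varpi(1-\kappa)}sS+\frac{\omega\alpha}s\big(|f|^2+|e|^2\big)+\frac{\omega E}V|\phi'|^2 .$$

Second, \eqref{mb} and $V^2>T$ give $2\ip b{\phi'}\ge(|b|^2)'+TV^2(|m|^2)'$. With the last relation of \eqref{rel}, we obtain
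$$-2\omega\ip\pi{\phi'}+\frac{2\omega}V\ip\phi{\phi'}+\frac{\omega E}V|\phi'|^2\ge-\frac{\omega E}V|q|^2+\frac\omega V(|b|^2)'+T\omega V(|m|^2)' .$$

Third, $s(q-e)=f+(1-s)e$, so
$$2\omega\ip\pi{q-e}\ge\frac\omega s\Big((|f|^2)'+(1-s)(|e|^2)'+2\gamma\ip f{f+e}\Big).$$

The weights $\omega/V$, $\omega V=\varpi\kappa/s$, $\omega/s$ and $\omega(1-s)/s$ decrease and vanish at $0$. Hence the four derivative terms have nonnegative integrals. The other terms in $f$ and $e$ have a nonnegative sum, by \eqref{sq} and $0\le\gamma\le\alpha$. So \eqref{second} yields
\begin{equation}\label{last}
\int\varpi(1-\kappa)S+\int|\varpi'|\Big(\frac{|\phi'|^2}V+2\kappa|\phi|^2\Big)\le\int\varpi M\frac gV|q|^2 .
\end{equation}

\smallskip
{\bf 6) Conclusion.} By convexity, $\int_\tau^0\varpi(1-\kappa)\ge(1-\kappa)\varpi^2/(2|\varpi'|)$. By \eqref{mono}, the first integral in \eqref{last} is therefore at least
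$$\int\frac{(1-\kappa)\kappa s\,\varpi^2}{4|\varpi'|}\,|q|^2 .$$
Since $V+\alpha^2/(2\kappa)\le3/(2M)$, the Cauchy-Schwarz inequality shows that the second integral is at least $\frac23\int M|\varpi'||q|^2$. Their sum is at least
$$\int\varpi M\sqrt{\tfrac23(1-\kappa)sV}\;|q|^2 .$$
In view of the last bound of \eqref{prof}, this is compatible with \eqref{last} only if $q\equiv0$. Then $\phi/E$ is constant, so $\phi\equiv0$. The Poisson equation gives $\rho\equiv0$, and then $u\equiv0$. \qed

\section{Nonlinear stability}\label{secN}

Theorem \ref{main} follows from the next statement.

\begin{theorem}\label{nonlin}
There is an absolute constant $p_0$ with the following property. Make the assumptions of Theorem \ref{main}, let $K>2p_0+2$, and let $U_a$ be given by Theorem \ref{approx}. Let $\|W_0\|_{H^3}\le\e^K$, with $W_0$ symmetric in case {\rm(a)}. For small $\e$, the solution $U^\e$ of \eqref{EP} with data $(\rho_a,u_a)|_{t=0}+W_0$ exists on $[0,t_*]$, and
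$$\sup_{[0,t_*]}\|U^\e-U_a\|_{H^3(\Omega)}\le\e^{K-p_0}.$$
\end{theorem}

\begin{proof}
The letter $p$ denotes absolute exponents, which may change from line to line.

For fixed $\e$, the map $\rho^\e\mapsto\na\phi^\e$ is locally Lipschitz from $H^3$ to $H^4$. All the characteristics of the Euler part leave the domain. So, as in \cite{GHR2}, the theory of \cite{BS} gives a unique local $H^3$ solution. It can be continued as long as its norm stays bounded and $v^\e-\sqrt T$ stays bounded below by a positive constant on the wall. In case (a) it is symmetric, by uniqueness.

Write $U^\e-U_a=(W,\phi)$ with $W=(\rho,u)$, and let $\mathcal N(t)=\sup_{[0,t]}\|W\|_{H^3}$. We work on the maximal interval on which $\mathcal N\le\e^{K/2}$.

\emph{The potential.} We have $\e^2\Delta\phi=N(e^\rho-1)-M(e^{-\phi}-1)$. Let $\phi_L$ solve the linear Poisson equation of \eqref{lin}. The Dirichlet inverse of $M-\e^2\Delta$ has norm $O(\e^{-4})$ from $H^2$ to $H^4$. A contraction argument therefore gives
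$$\|\phi\|_{H^4}\le\e^{-p}\|\rho\|_{H^2},\qquad \|\phi-\phi_L\|_{H^4}\le\e^{-p}\|\rho\|_{H^2}^2 .$$

\emph{The low norm.} The pair $(W,\phi_L)$ solves \eqref{lin} with $\|H\|_{H^1}\le\e^{-p}(\e^K+\mathcal N^2)$. Proposition \ref{propL}, applied to $W-W_0$, gives
\begin{equation}\label{low}
\|W\|_{L^2(0,t;L^2)}\le\e^{-p}\big(\e^K+\mathcal N(t)^2\big).
\end{equation}

\emph{The high norm.} We regard $\na\phi$ as a source in the Euler system for $W$, and apply three space derivatives. The linear commutators of top order are $O(a/d)|\na^3W|$. The other terms are bounded in $L^2$ by $C\|W\|_{H^3}+\e^{-p}\|W\|_{H^2}+C\e^K$.

We use the energy $T|\na^3\rho|^2+|\na^3u|^2$ with the weight $\exp\big(A\int_0^x\chi(\cdot/x_1)\,a/d\big)$. This weight is bounded uniformly in $\e$, because $\int_0^{x_1}a/d\lesssim1$. By Theorem \ref{approx} iv), the normal flux of this energy is positive definite for $x\le x_1$. So the boundary term has the right sign, and for large $A$ the derivative of the weight absorbs all the terms $O(a/d)|\na^3W|^2$ near the wall.

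Adding $\|W\|_{L^2}^2$, we obtain an energy $\cE_3\approx\|W\|_{H^3}^2$. Using $\|W\|_{H^2}\lesssim\|W\|_{H^3}^{2/3}\|W\|_{L^2}^{1/3}$, we find
$$\frac{d\cE_3}{dt}\le C\cE_3+\e^{-p}\|W\|^2_{L^2}+C\e^{2K}.$$

Gronwall's lemma and \eqref{low} give $\mathcal N\le\e^{-p}(\e^K+\mathcal N^2)$. If $K/2>p+1$, this implies $\mathcal N\le2\e^{K-p}\ll\e^{K/2}$. The solution therefore exists up to $t_*$ and satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K$ large. Since $H^3\subset C^1$, it suffices to check the conclusions for $U_a$. The upper bounds in i) follow from Theorem \ref{approx} ii) and from
$$\sP^3a\lesssim(\e/d)^2+\e^{3/5}r^{-1/4}.$$
Statement ii) follows from Theorem \ref{approx} iii). It implies the lower bound in i), because $V>c$. Statement iii) follows from ii) and from the bound $-\pa_xv_a\ge c_1a/d$.
\end{proof}

\end{document}
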